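\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\MU}{\mathrm{MU}}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\pr}{pr}

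\title{Alexandroff's problem for mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of a countably infinite amenable group on a compact metrisable space of integral cohomological dimension at most two has mean dimension zero. On the other hand, every such group has a free minimal action of infinite mean dimension on a space of integral cohomological dimension three. This settles the analogue of Alexandroff's problem for mean dimension. The threshold is one higher than it is for covering dimension.

As an application, crossed products of free minimal $\Z^d$-actions are $\mathcal Z$-stable in cohomological dimension two, even when the space is infinite-dimensional, and can fail to be so in cohomological dimension three.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Alexandroff's problem}
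There are two classical ways to measure the dimension of a compactum (a compact metrisable space) $X$. The covering dimension $\dim X$ is at most $n$ if every map from a closed subset of $X$ to the sphere $S^n$ extends over $X$. The integral cohomological dimension $\dim_\Z X$ is defined in the same way, using the Eilenberg--MacLane space $K(\Z,n)$ in place of $S^n$. Alexandroff proved that the two agree whenever $\dim X$ is finite (\cite{Al}). His question of whether finite cohomological dimension forces finite covering dimension stayed open for half a century.

Mean dimension, introduced by Gromov (\cite{Gr}) and developed by Lindenstrauss and Weiss (\cite{LW}), is the dynamical version of covering dimension. It counts the parameters per unit of time needed to describe an orbit. It vanishes for all actions of infinite amenable groups on finite-dimensional compacta, and many theorems first proved for finite-dimensional systems are now known to need only this vanishing. The dynamical form of Alexandroff's question is therefore the following: \emph{does finite cohomological dimension force mean dimension zero?} Our main result answers this in every dimension.

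\begin{introtheorem}\label{A}
Let $G$ be a countably infinite amenable group and let $n\geq0$. The following are equivalent:
\begin{enumerate}[(i)]
\item\label{A1} every action of $G$ on a compactum $X$ with $\dim_\Z X\leq n$ has mean dimension zero;
\item\label{A2} every free minimal action of $G$ on a compactum $X$ with $\dim_\Z X\leq n$ has finite mean dimension;
\item\label{A3} $n\leq2$.
\end{enumerate}
\end{introtheorem}

We have not found the question in print in exactly this form, but the comparison between mean dimension and ordinary cohomology has been studied before. Tsukamoto used cohomological dimension theory to compute the mean dimension of full shifts over finite-dimensional alphabets (\cite{Ts}). Hirshberg and Phillips defined a variant of mean dimension by means of cup products in \v Cech cohomology, and used it to bound radii of comparison from below (\cite{HP}). For the three-dimensional examples in Theorem~\ref{A}, the \v Cech cohomology of every closed pair vanishes above degree three, so their mean dimension has to be detected in another way.

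\subsection*{The theorems of Dranishnikov and Dydak--Walsh}
The original problem was solved by Dranishnikov with an example of cohomological dimension three (\cite{Dr}). His argument uses the fact that $K(\Z,3)$ is invisible to $K$-theory with finite coefficients. Dydak and Walsh then used the Sullivan conjecture to reach the best possible bound.

\begin{theorem*}[Dydak--Walsh; \cite{DW}]
There is a compactum $K$ with $\dim_\Z K=2$ and $\dim K=\infty$.
\end{theorem*}

Thus covering dimension does not distinguish cohomological dimension two from cohomological dimension three. Infinite-dimensional compacta of cohomological dimension two also carry free minimal actions (Proposition~\ref{prop:two}), so Theorem~\ref{A}\ref{A3}$\Rightarrow$\ref{A1} does not reduce to the finite-dimensional case even for these actions.

The difference appears when one takes large powers of a fixed cover. For a finite open cover $\V$ of $X$, write $\D(\V)$ for the least order of a finite open refinement, and $\V^{\times r}$ for the product cover of $X^r$. One always has $\D(\V^{\times r})\leq r\D(\V)$. In cohomological dimension two this can be improved by a definite factor.

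\begin{introtheorem}\label{B}
Let $X$ be a compactum with $\dim_\Z X\leq2$, and let $\V$ be a finite open cover of $X$. There is a constant $c\geq0$ such that
\[
\D(\V^{\times r})\leq\big(\tfrac23\D(\V)+3\big)r+c,\qquad r\geq1.
\]
\end{introtheorem}

By contrast, Dranishnikov's $K$-theoretic obstruction survives in dynamics. The same holds for the other Morava $K$-theories.

\begin{introtheorem}\label{C}
Let $h$ be a Morava $K$-theory at an odd prime. Let $\mathcal L$ be a non-empty countable family of countable CW complexes with $\tilde h_*(L)=0$ for all $L\in\mathcal L$. Then every countably infinite amenable group has a free minimal action of infinite mean dimension on a compactum for which every $L\in\mathcal L$ is an absolute extensor.
\end{introtheorem}

\subsection*{Crossed products}
Toms and Winter proved that the crossed product of a minimal homeomorphism of an infinite finite-dimensional compactum absorbs the Jiang--Su algebra $\mathcal Z$ (\cite{TW}). This is the regularity property needed for classification by $K$-theory and traces. Giol and Kerr showed that the dimension hypothesis cannot simply be dropped (\cite{GK}). Together with \cite{EN1,Ni,OAI,EN2}, Theorem~\ref{A} determines how far it can be replaced by a cohomological one.

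\begin{introcorollary}\label{Cor}
Let $d\geq1$.
\begin{enumerate}[(i)]
\item If $\Z^d$ acts freely and minimally on a compactum $X$ with $\dim_\Z X\leq2$, then $C(X)\rtimes\Z^d$ is $\mathcal Z$-stable.
\item There is a free minimal action of $\Z^d$ on a compactum $X$ with $\dim_\Z X=3$ such that $C(X)\rtimes\Z^d$ has infinite radius of comparison. In particular, it is not $\mathcal Z$-stable.
\end{enumerate}
\end{introcorollary}

\section{Discussion of methods}

\subsection{Cohomological dimension two}
A cover of order $3n$ can be encoded by $n$ maps $X\to[0,1]^3$. If each of them could be pushed to the boundary of the cube, keeping the points already there in their faces, the order would drop to $2n$. The hypothesis $\dim_\Z X\leq2$ only provides maps into $K(\Z,2)=\CP^\infty$, rather than into the boundary sphere $\CP^1$. However, $\CP^\infty$ has cells only in even dimensions, so the remaining obstruction vanishes in complex cobordism.

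The nilpotence theorem of Devinatz, Hopkins and Smith (\cite{DHS}) turns this into geometric information about $X^r$. We use it to cover $X^r$ by $o(r)$ open sets, on each of which all $nr$ maps can be pushed to the boundary. We then pass between these local solutions one cube at a time, so that only $o(r)$ cubes are in transit at any point.

The scheme of compressing powers of a map into a product of cubes, in order to lower the growth rate of a cover, comes from OpenAI's work on the radius of comparison (\cite{OAI}), as presented by Elliott and Niu in \cite{EN2}. There the input is an embedding of vector bundles; here it is the extension property of $\CP^\infty$. The use of joins to record local solutions is due to Schwarz (\cite{Sc}), and the stable Euler class criterion in Lemma~\ref{lem:stable} is a diagrammatic form of the one in \cite{KW}.

\subsection{Cohomological dimension three}
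As in the constructions of Edwards and Walsh (\cite{Wa}) and Dranishnikov (\cite{Dr}), we solve extension problems one after another by adjoining new coordinates. To keep the space compact, each new coordinate must take values in a finite subcomplex of $K(\Z,3)$. For an action, a single finite subcomplex has to serve for all translates of the problem, and has to preserve infinitely many cohomology classes. Lemma~\ref{lem:one} gives such a choice, depending only on the range of the map to be extended.

The result is a shift space defined by local rules. We find a minimal subsystem by freezing coordinates on a set of small density, following \cite{LW,GK}. The coordinates left free carry the mean dimension.

\subsection{Organisation of the argument}
Section~\ref{S:joins} contains the homotopy theory. It is applied in Section~\ref{S:two} to prove Theorem~\ref{B} and the positive half of Theorem~\ref{A}. Sections~\ref{S:rules} and~\ref{S:minimal} are independent of these two sections and prove Theorem~\ref{C}. The proofs of Theorem~\ref{A} and Corollary~\ref{Cor} are completed in Section~\ref{S:final}.

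\section{Preliminaries}

\subsection{Absolute extensors}
A CW complex $L$ is an \emph{absolute extensor} for a compactum $X$ if every continuous map from a closed subset of $X$ to $L$ extends over $X$. This passes to closed subsets of $X$. For an abelian group $R$, one writes $\dim_R X\leq n$ if $K(R,n)$ is an absolute extensor for $X$; see \cite{Dr2} for a survey.

A map from a compactum to $L$ has image in a finite subcomplex, and finite complexes are absolute neighbourhood retracts. Hence such maps extend to neighbourhoods, and sufficiently close maps into a finite complex are homotopic. By Borsuk's homotopy extension theorem, whether a map on a closed subset extends depends only on its homotopy class.

\begin{lemma}\label{lem:fibres}
Let $\pi\colon X\to Y$ be a map of compacta with $Y$ zero-dimensional. If $L$ is an absolute extensor for every fibre of $\pi$, then it is an absolute extensor for $X$.
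\end{lemma}

\begin{proof}
Let $C\subseteq X$ be closed and let $\psi\colon C\to L$. For $y\in Y$, extend $\psi$ over $C\cup\pi^{-1}(y)$, and then over a neighbourhood of this set. The neighbourhood contains $\pi^{-1}(V)$ for some clopen $V\ni y$. Patch these extensions along a finite clopen partition of $Y$.
\end{proof}

\subsection{Covers and mean dimension}
The \emph{order} of a finite cover is one less than the largest number of members with a common point. The quantity $\D$ does not increase under pulling back, and $\D(\U\vee\V)\leq\D(\U)+\D(\V)$; see \cite{LW}.

Call an open set \emph{$\V$-small} if it is a finite disjoint union of open sets, each contained in a member of $\V$. A finite cover of order at most $m$ by $\V$-small sets witnesses $\D(\V)\leq m$. We also use the standard converse.

\begin{lemma}\label{lem:colour}
If $\V$ is a finite open cover of a compactum $X$ and $\D(\V)\leq m$, then there are closed sets $C_0,\dots,C_m$ covering $X$ and $\V$-small open sets $V_i\supseteq C_i$.
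\end{lemma}

\begin{proof}
Use a partition of unity to map $X$ to the nerve of a refinement of order at most $m$. In the barycentric subdivision of the nerve, the open stars of the barycentres of the $i$-simplices are pairwise disjoint. Let $V_i$ be the preimage of their union, and let $(C_i)$ be a closed shrinking of $(V_i)$.
\end{proof}

Let a countable amenable group $G$ act on $X$. For finite $F\subseteq G$, put $\U^F\coloneqq\bigvee_{g\in F}g^{-1}\U$. The ratio $\D(\U^F)/|F|$ converges as $F$ becomes more and more left invariant, and $\mdim(X,G)$ is the supremum of these limits over all finite open covers $\U$ (\cite{LW}).

We need the following consequence of the Ornstein--Weiss quasi-tiling theorem (\cite{OW}). Given $\epsilon>0$, there are finite sets $S_1,\dots,S_t\subseteq G$, as left invariant as we wish, such that for every sufficiently left invariant finite set $F$ there are finite sets $T_1,\dots,T_t\subseteq G$ with
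\begin{equation}\label{eq:OW}
\Big|F\setminus\bigcup_{i}S_iT_i\Big|\leq\epsilon|F|\qquad\text{and}\qquad\sum_i|S_i||T_i|\leq(1+\epsilon)|F|.
\end{equation}

\subsection{Morava $K$-theory}\label{SS:Morava}
Let $h$ be a Morava $K$-theory at an odd prime $p$. Its coefficient ring is a graded field. So on finite complexes $h^*$ is dual to $h_*$, and the K\"unneth formula holds.

We extend $h^*$ to compacta by the \v Cech construction, as the colimit over the nerves of finite open covers. The extension is homotopy invariant, takes inverse limits of compacta to colimits, and has natural Mayer--Vietoris sequences for covers by two closed sets. Passing to the colimit in the K\"unneth formula gives
\begin{equation}\label{eq:Kunneth}
h^*(W\times K)\cong h^*(W)\otimes_{h^*}h^*(K)
\end{equation}
for a compactum $W$ and a finite complex $K$.

\begin{theorem}[\cite{AH,RW}]\label{thm:acyclic}
The reduced homology of $K(\Z,3)$ and of $K(\Z/p,2)$ vanishes in the first Morava $K$-theory at $p$.
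\end{theorem}

\subsection{The nilpotence theorem}
Let $\Sph$ be the sphere spectrum, $\MU$ the complex cobordism spectrum, and $I\to\Sph$ the fibre of the unit $\Sph\to\MU$. Recall that $\pi_*\MU$ vanishes in odd degrees. We use the nilpotence theorem in the form, due to Hopkins and Smith, of a sublinear vanishing curve for the Adams--Novikov filtration.

\begin{theorem}[{Hopkins--Smith; see \cite[Section 3]{Ma} and \cite[Appendix B]{BHS}}]\label{thm:HS}
For every $\epsilon>0$ there is $c\geq0$ such that the map
\[
\pi_d(I^{\wedge k}\wedge E)\longrightarrow\pi_d(E)
\]
is zero for every connective spectrum $E$, every $d\geq0$ and every $k\geq\epsilon d+c$.
\end{theorem}

This is often stated one prime at a time, with $\mathrm{BP}$ in place of $\MU$. That version implies the one above. Indeed, an element of an abelian group vanishes if all its localisations do, and the ring map $\MU\to\mathrm{BP}$ compares the two filtrations. Only finitely many primes affect the constant: the fibre of $\Sph_{(p)}\to\mathrm{BP}$ is $(2p-3)$-connective, so any $k>d/(2p-3)$ works at $p$.

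\section{Sections of joins}\label{S:joins}

In this section we show that a lifting problem which can be solved in complex cobordism has an actual solution in a join of few copies of its target. We work in the $\infty$-category $\mathcal S$ of spaces, so all limits, colimits and fibres are homotopical.

Let $\mathcal C$ be a small $\infty$-category. A \emph{section} of a functor $Z\colon\mathcal C\to\mathcal S$ is a map to $Z$ from the terminal functor. A \emph{cell structure of dimension $d$} on $\mathcal C$ is a sequence
\[
\emptyset=P_{-1}\to P_0\to\dots\to P_d
\]
in $\Fun(\mathcal C,\mathcal S)$ such that $P_d$ is terminal, and $P_n$ is obtained from $P_{n-1}$ by attaching finitely many cells $\Map(u,-)\times D^n$, with $u\in\mathcal C$, along $\Map(u,-)\times S^{n-1}$. We put $P_n\coloneqq P_d$ for $n>d$. For a functor $E$ from $\mathcal C$ to spectra, write $\Gamma(E)$ for its limit; $\Gamma$ is lax monoidal. Induction over the cells, together with the Yoneda lemma, gives the following facts.
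\begin{enumerate}[(a)]
\item\label{f:lift} If $Z\to Z'$ has $(n-1)$-connected fibres at every object, then every map $P_n\to Z'$ lifts to $Z$.
\item\label{f:conn} The values of $P_n$ are $(n-1)$-connected, as they become contractible after attaching cells of dimension greater than $n$.
\item\label{f:gamma} $\Gamma(E)$ is a finite iterated extension of spectra $\Sigma^{-n}E(u)$, one for each cell $\Map(u,-)\times D^n$. In particular, $R\wedge\Gamma(E)\simeq\Gamma(R\wedge E)$ for every spectrum $R$, and $\Sigma^d\Gamma(E)$ is connective if the values of $E$ are.
\end{enumerate}

For $Z\colon\mathcal C\to\mathcal S$, define $TZ$ by the cofibre sequence
\begin{equation}\label{eq:cofibre}
\Sigma^\infty_+Z\longrightarrow\Sph\longrightarrow TZ,
\end{equation}
where $\Sph$ is regarded as a constant functor. The values of $TZ$ are connective. The \emph{Euler class} $e(Z)\in\pi_0\Gamma(TZ)$ is the image of $1\in\pi_0\Gamma(\Sph)$. The map from the objectwise join $Z*Z'$ to the point is the pushout product of the corresponding maps for $Z$ and $Z'$. Therefore
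\begin{equation}\label{eq:mult}
T(Z*Z')\simeq TZ\wedge TZ'\qquad\text{and}\qquad e(Z*Z')=e(Z)e(Z').
\end{equation}

\begin{lemma}\label{lem:stable}
Suppose that $\mathcal C$ has a cell structure, that the values of $Z$ are $a$-connected with $a\geq1$, and that $e(Z)=0$. Then there is a map $P_{2a}\to Z$.
\end{lemma}

\begin{proof}
Let $Z'$ be the fibre of $\Omega^\infty\Sigma^\infty_+Z\to\Omega^\infty\Sph$ over $1$. By \eqref{eq:cofibre}, the vanishing of $e(Z)$ says that $Z'$ has a section. There is a natural map $Z\to Z'$. At an object $u$, a choice of base point identifies it with the stabilisation map $Z(u)\to\Omega^\infty\Sigma^\infty Z(u)$. This has $2a$-connected fibres by the Freudenthal suspension theorem. Now apply \ref{f:lift}.
\end{proof}

Say that $Z$ has an \emph{$\MU$-section} if $1\in\pi_0\Gamma(\MU)$ lifts to $\pi_0\Gamma(\MU\wedge\Sigma^\infty_+Z)$. Equivalently, $e(Z)$ maps to zero in $\pi_0\Gamma(\MU\wedge TZ)$. In this case all values of $Z$ are non-empty.

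\begin{proposition}\label{prop:join}
For every $\epsilon>0$ there is $c\geq0$ with the following property. If $\mathcal C$ has a cell structure of dimension $d$ and $Z\colon\mathcal C\to\mathcal S$ has an $\MU$-section, then the $k$-fold join $Z^{*k}$ has a section for some $k$ with $1\leq k\leq\epsilon d+c$.
\end{proposition}

\begin{proof}
Choose $j\geq1$ with $(j+1)2^{-j}\leq\epsilon$, and let $c_0$ be the constant given by Theorem~\ref{thm:HS} for $2^{-j}$. Put
\[
\ell\coloneqq\lceil2^{-j}d+c_0\rceil+2\qquad\text{and}\qquad W\coloneqq Z^{*\ell}.
\]
By the hypothesis and \ref{f:gamma}, $e(Z)$ lifts to $\pi_0(I\wedge\Gamma(TZ))$. So by \eqref{eq:mult}, the class $e(W)=e(Z)^\ell$ lifts to
\[
\pi_0\big(I^{\wedge\ell}\wedge\Gamma(TW)\big)=\pi_d\big(I^{\wedge\ell}\wedge\Sigma^d\Gamma(TW)\big).
\]
Since $\Sigma^d\Gamma(TW)$ is connective, Theorem~\ref{thm:HS} gives $e(W)=0$.

A join of $\ell$ non-empty spaces is $(\ell-2)$-connected, so \ref{f:lift} provides a map $P_{\ell-1}\to W$. Each further copy of $W$ now doubles the dimension that we can reach. Indeed, let $a\geq1$. The values of $P_a*W$ are $a$-connected by \ref{f:conn}, and $e(P_a*W)=0$ by \eqref{eq:mult}. Lemma~\ref{lem:stable} therefore gives a map
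\[
P_{2a}\longrightarrow P_a*W.
\]
Using this $j$ times, we obtain a map
\[
P_{2^j(\ell-1)}\longrightarrow P_{\ell-1}*W^{*j}\longrightarrow W^{*(j+1)}.
\]
Its domain is terminal, because $2^j(\ell-1)\geq d$. So we may take $k\coloneqq(j+1)\ell$, which is at most $\epsilon d+(j+1)(c_0+3)$.
\end{proof}

\section{Cohomological dimension two}\label{S:two}

\subsection{Compressing powers}
Given maps $f,f'\colon X\to[0,1]^q$, we say that $f'$ is \emph{subordinate} to $f$ if, for every $x$, the point $f'(x)$ lies in the smallest closed face containing $f(x)$. Equivalently, every coordinate of $f(x)$ equal to $0$ or $1$ is unchanged in $f'(x)$.

\begin{proposition}\label{prop:compress}
Let $X$ be a compactum with $\dim_\Z X\leq2$, let $f\colon X\to[0,1]^{3n}$ be continuous with $n\geq1$, and let $\epsilon>0$. Then there is $c\geq0$ such that, for every $r\geq1$, there is a continuous map $f'\colon X^r\to[0,1]^{3nr}$ subordinate to $f^{\times r}$, each of whose values has at most $(2n+\epsilon)r+c$ coordinates in $(0,1)$.
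\end{proposition}

\begin{proof}
Put $Q\coloneqq[0,1]^3$, identify $\partial Q$ with $\CP^1$, and write $f=(f_1,\dots,f_n)$ with $f_i\colon X\to Q$. As $\CP^\infty=K(\Z,2)$ is an absolute extensor for $X$, there are $N\geq1$ and maps $\phi_i\colon X\to\CP^N$ which agree with $f_i$ on $f_i^{-1}(\partial Q)$. Note that $N$ does not depend on $r$.

Let $J$ be the poset of non-empty closed faces of $Q$. Define two $J$-diagrams of spaces, whose maps are inclusions, by
\[
Z(\sigma)\coloneqq\sigma\cap\partial Q,\qquad
B(\sigma)\coloneqq\begin{cases}\sigma,&\sigma\neq Q,\\ \CP^N,&\sigma=Q.\end{cases}
\]
Then
\begin{equation}\label{eq:carrier}
f_i(x)\in\sigma\quad\Longrightarrow\quad\phi_i(x)\in B(\sigma).
\end{equation}
For $m\geq1$, identify $J^m$ with the poset of faces of $Q^m$. Let $B_m$ and $Z_m$ be the $J^m$-diagrams given by $B_m(\sigma_1,\dots,\sigma_m)\coloneqq\prod_bB(\sigma_b)$ and $Z_m(\sigma_1,\dots,\sigma_m)\coloneqq\prod_bZ(\sigma_b)$.

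\emph{Step 1: the cell structure.} Give $\CP^N$ the CW structure consisting of the proper faces of $Q$ and one cell in each of the dimensions $4,6,\dots,2N$. For each cell of $(\CP^N)^m$, there is a least $\sigma\in J^m$ such that the subcomplex $B_m(\sigma)$ contains it. Thus $B_m$ is built, skeleton by skeleton, from finitely many free cells $J^m(\sigma,-)\times D^q$ with $q\leq2Nm$.

Let $\mathcal C_m\to J^m$ be the left fibration classified by $B_m$. Then
\[
\Fun(\mathcal C_m,\mathcal S)\simeq\Fun(J^m,\mathcal S)_{/B_m}
\]
(see \cite[Corollary 5.1.6.12]{Lu}), and the cells of $B_m$ give $\mathcal C_m$ a cell structure of dimension $2Nm$. We regard $J^m$-diagrams as functors on $\mathcal C_m$ by pulling back. A section of such a diagram of spaces is a map to it from $B_m$. Likewise, for a diagram $E$ of spectra, $\Gamma(E)$ is the spectrum of maps from $\Sigma^\infty_+B_m$ to $E$.

\emph{Step 2: $Z_m$ has an $\MU$-section.} First let $m=1$. For a proper face $\sigma$ the space $Z(\sigma)$ is contractible, so $TZ(\sigma)=0$. Also $TZ(Q)\simeq\Sigma^3\Sph$. By \ref{f:gamma}, the spectrum $\Gamma(\MU\wedge TZ)$ is an iterated extension of the spectra $\Sigma^{3-q}\MU$ for $q=4,6,\dots,2N$. These all have trivial $\pi_0$. Hence $\pi_0\Gamma(\MU\wedge TZ)=0$, and $Z$ has an $\MU$-section.

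This section is a map of diagrams $\Sigma^\infty_+B\to\MU\wedge\Sigma^\infty_+Z$ lifting the composite $\Sigma^\infty_+B\to\Sph\to\MU$. Take the external smash product of $m$ copies of it, and apply the multiplication $\MU^{\wedge m}\to\MU$. The result is an $\MU$-section of $Z_m$.

\emph{Step 3: a map into a join.} Take $m\coloneqq nr$ and apply Proposition~\ref{prop:join} with $\epsilon/(2Nn)$. We obtain a map $B_m\to Z_m^{*k}$ in $\Fun(J^m,\mathcal S)$ with $k\leq\epsilon r+c$, where $c$ is independent of $r$. Since $B_m$ is built from free cells, it is cofibrant in the projective model structure, and so the map is represented by a strict natural transformation. In other words, there is a continuous map
\[
\rho\colon(\CP^N)^m\longrightarrow\big((\partial Q)^m\big)^{*k}
\]
such that $\rho(B_m(\sigma))\subseteq Z_m(\sigma)^{*k}$ for every $\sigma\in J^m$.

\emph{Step 4: interpolation.} Write a point of the join as $\sum_{l=1}^ks_lz^l$, where $s_l\geq0$, $\sum_ls_l=1$ and $z^l=(z^l_1,\dots,z^l_m)\in(\partial Q)^m$. Divide $[0,m]$ into consecutive intervals of lengths $ms_1,\dots,ms_k$. Let $w_{b,l}(s)$ be the length of the intersection of the $l$-th of these intervals with $[b-1,b]$. The functions $w_{b,l}$ are continuous, $\sum_lw_{b,l}=1$, and $w_{b,l}(s)=0$ when $s_l=0$. So
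\[
\Theta\Big(\sum_ls_lz^l\Big)\coloneqq\Big(\sum_lw_{b,l}(s)z^l_b\Big)_{b=1}^m
\]
defines a continuous map from the join to $Q^m$. Faces are convex, so $\Theta(Z_m(\sigma)^{*k})\subseteq\sigma$.

At most $k-1$ of the intervals $[b-1,b]$ have a division point in their interior. For every other $b$, the $b$-th component of $\Theta$ equals some $z^l_b\in\partial Q$. Hence each value of $\Theta$ has at most $2m+k-1$ coordinates in $(0,1)$.

Finally, put $f'\coloneqq\Theta\circ\rho\circ(\phi_1,\dots,\phi_n)^{\times r}$. This is subordinate to $f^{\times r}$ by \eqref{eq:carrier}, and $2m+k-1\leq(2n+\epsilon)r+c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $n\coloneqq\lfloor\D(\V)/3\rfloor+1$. Lemma~\ref{lem:colour} gives closed sets $C_0,\dots,C_{3n}$ covering $X$ and $\V$-small open sets $V_i\supseteq C_i$. Choose $f\colon X\to[0,1]^{3n}$ whose $i$-th coordinate is $1$ on $C_i$ and $0$ off $V_i$, for $1\leq i\leq3n$. The cube is covered by the open sets
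\[
O_0\coloneqq\{t:t_i<1\text{ for all }i\},\qquad O_i\coloneqq\{t:t_i>0\},\quad1\leq i\leq3n.
\]
If $O_i$ meets the smallest face containing $f(x)$, then $x\in V_i$. For $i\geq1$ this holds because the $i$-th coordinate of $f(x)$ is non-zero. For $i=0$, no coordinate of $f(x)$ is $1$, and so $x\in C_0$.

Apply Proposition~\ref{prop:compress} with $\epsilon=1$. By the previous paragraph, the resulting map $f'$ satisfies
\[
(f')^{-1}(O_{i_1}\times\dots\times O_{i_r})\subseteq V_{i_1}\times\dots\times V_{i_r},
\]
and the set on the right is $\V^{\times r}$-small. The image of $f'$ lies in a skeleton of the cube of dimension at most $(2n+1)r+c$. On this skeleton, the cover by the sets $O_{i_1}\times\dots\times O_{i_r}$ has a finite open refinement of order at most $(2n+1)r+c$. Its pullback is a cover of $X^r$ by $\V^{\times r}$-small sets. Since $2n+1\leq\frac23\D(\V)+3$, the theorem follows.
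\end{proof}

\subsection{Vanishing of mean dimension}

\begin{theorem}\label{thm:zero}
Every action of a countably infinite amenable group $G$ on a compactum $X$ with $\dim_\Z X\leq2$ has mean dimension zero.
\end{theorem}

\begin{proof}
Fix a finite open cover $\U$, and put $\delta\coloneqq\lim_F\D(\U^F)/|F|$. This is finite, being at most $\D(\U)$. Let $\epsilon>0$. Choose $S_1,\dots,S_t$ as in \eqref{eq:OW}, so invariant that
\[
\D(\U^{S_i})\leq(\delta+\epsilon)|S_i|\qquad\text{and}\qquad|S_i|\geq1/\epsilon.
\]
The second condition can be met because $G$ is infinite. Let $c_i$ be the constant given by Theorem~\ref{B} for the cover $\U^{S_i}$.

Let $F$ be sufficiently invariant, and choose $T_1,\dots,T_t$ as in \eqref{eq:OW}. If $T_i$ is non-empty, the pullback of $(\U^{S_i})^{\times|T_i|}$ along $x\mapsto(gx)_{g\in T_i}$ refines $\U^{S_iT_i}$. So subadditivity and Theorem~\ref{B} give
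\begin{align*}
\D(\U^F)&\leq\sum_i\Big(\big(\tfrac23(\delta+\epsilon)|S_i|+3\big)|T_i|+c_i\Big)+\epsilon|F|\D(\U)\\
&\leq\big(\tfrac23(\delta+\epsilon)+3\epsilon\big)(1+\epsilon)|F|+\epsilon|F|\D(\U)+\sum_ic_i.
\end{align*}
Divide by $|F|$, take the limit over $F$, and let $\epsilon\to0$. This gives $\delta\leq\frac23\delta$, so $\delta=0$.
\end{proof}

Every countably infinite group has a free minimal action on the Cantor set: take a minimal subsystem of a free Cantor action, which exists by \cite{HM}. The standard device of blowing up one orbit shows that Theorem~\ref{thm:zero} covers infinite-dimensional minimal systems.

\begin{proposition}\label{prop:two}
Every countably infinite group $G$ has a free minimal action on a compactum $X$ with $\dim_\Z X=2$ and $\dim X=\infty$.
\end{proposition}

\begin{proof}
Let $K$ be the Dydak--Walsh compactum, and let $(k_n)$ be a sequence having every point of $K$ as a cluster point. Let $Y$ be a free minimal Cantor $G$-system and fix $y_0\in Y$. Choose disjoint non-empty clopen sets $V_n\subseteq Y\setminus\{y_0\}$ converging to $y_0$. Define a continuous map $\theta\colon Y\setminus\{y_0\}\to K$ to be $k_n$ on $V_n$ and $k_1$ elsewhere. Let $X\subseteq Y\times K^G$ be the closure of the invariant set
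\[
\big\{(y,(\theta(gy))_{g\in G}):y\notin Gy_0\big\}.
\]
For $(y,x)\in X$ we have $x_g=\theta(gy)$ whenever $gy\neq y_0$. So the fibres of $X\to Y$ are singletons off $Gy_0$, and copies of $K$ over $Gy_0$. Lemma~\ref{lem:fibres} now gives the claims about dimension. The action is free since $Y$ is free. A non-empty closed invariant subset of $X$ maps onto $Y$, so it contains all the singleton fibres. These are dense, so the action is minimal.
\end{proof}

\section{Solving extension problems equivariantly}\label{S:rules}

In this section and the next, $h$ and $\mathcal L$ are as in Theorem~\ref{C}, and $G$ is a countably infinite amenable group.

\subsection{Adjoining one coordinate}
Call an inclusion $K\subseteq A$ of non-empty finite complexes \emph{$h$-null} if it induces zero on $\tilde h_*$. It then induces the same map on $h_*$, and hence on $h^*$, as a constant map to a point of $K$. Every non-empty finite subcomplex $K$ of some $L\in\mathcal L$ has an $h$-null inclusion into a larger finite subcomplex of $L$. This is because $\tilde h_*(K)$ is finitely generated, while $\tilde h_*(L)=0$ is the colimit of the homology of the finite subcomplexes.

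\begin{lemma}\label{lem:one}
Let $K\subseteq A$ be $h$-null. Let $W$ be a compactum, $U\subseteq W$ an open set and $\phi\colon\overline U\to K$ a continuous map. Then
\[
W'\coloneqq\{(w,a)\in W\times A:a=\phi(w)\text{ if }w\in U\}
\]
is compact, and the projection $\pi\colon W'\to W$ is injective on $h^*$.
\end{lemma}

\begin{proof}
Put $C\coloneqq W\setminus U$, so that $W=\overline U\cup C$ and $\overline U\cap C=\partial U$. The space $W'$ is the union of two compact sets, namely the graph of $\phi$ and $C\times A$. They meet in the graph of $\phi|_{\partial U}$. We identify these graphs with $\overline U$ and $\partial U$. Then $\pi$ induces a map from the first to the second of the Mayer--Vietoris sequences
\begin{gather*}
h^{*-1}(\overline U)\oplus h^{*-1}(C)\xrightarrow{\alpha}h^{*-1}(\partial U)\xrightarrow{\beta}h^*(W)\to h^*(\overline U)\oplus h^*(C),\\
h^{*-1}(\overline U)\oplus h^{*-1}(C\times A)\xrightarrow{\alpha'}h^{*-1}(\partial U)\xrightarrow{\beta'}h^*(W')\to h^*(\overline U)\oplus h^*(C\times A).
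\end{gather*}
It is the identity on the second terms. It is injective on the last terms, because $C\times A\to C$ has a section.

Fix $a_0\in K$. The map $\partial U\to C\times A$ appearing in $\alpha'$ is $w\mapsto(w,\phi(w))$, which factors through $C\times K$. By \eqref{eq:Kunneth} and the hypothesis on $K\subseteq A$, it induces the same map on $h^*$ as $w\mapsto(w,a_0)$. Consequently $\alpha$ and $\alpha'$ have the same image, and so $\ker\beta=\ker\beta'$.

Now suppose $\pi^*u=0$. Then $u$ vanishes on $\overline U$ and on $C$, so $u=\beta(v)$ for some $v$. As $\beta'(v)=\pi^*u=0$, we get $u=\beta(v)=0$.
\end{proof}

\subsection{A shift space defined by local rules}
Let $\Lambda\coloneqq G\times\{0,1,2,\dots\}$. We call $(g,j)\in\Lambda$ a \emph{site} of \emph{level} $j$, and write $(g,j)g'\coloneqq(gg',j)$. We will choose an alphabet $A_j$ for each level, starting with the infinite torus $A_0\coloneqq\T^\N$. For $E\subseteq\Lambda$, put $A^E\coloneqq\prod_{(g,j)\in E}A_j$, and let $\pr_E$ denote restriction to $E$. The group acts on $A^\Lambda$ by $(gx)(v)\coloneqq x(vg)$.

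A \emph{task} is a triple $(E,U,\phi)$, where $E\subseteq\Lambda$ is finite, $U\subseteq A^E$ is open, and $\phi$ is a map from $\overline U$ to some $L\in\mathcal L$. Once the alphabets of the levels occurring in $E$ have been chosen, we list countably many tasks for $E$, as follows. Let $U$ range over a countable base of $A^E$ which is closed under finite unions. For each such $U$ and each $L\in\mathcal L$, list one map in each homotopy class of maps $\overline U\to L$. There are countably many classes, since $L$ has countably many finite subcomplexes and the space of maps into each of them is separable.

For $j=1,2,\dots$ in turn, select a listed task $(E_j,U_j,\phi_j)$ which involves only levels below $j$. Choose an $h$-null inclusion $K_j\subseteq A_j$ of finite subcomplexes of its target, with the image of $\phi_j$ contained in $K_j$. This defines the alphabet $A_j$. By a diagonal enumeration, we arrange that every task that is ever listed is eventually selected.

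For $j\geq1$, the \emph{rule at the site $(g,j)$} is the condition
\begin{equation}\label{eq:rule}
\pr_{E_j}(gx)\in U_j\quad\Longrightarrow\quad x(g,j)=\phi_j(\pr_{E_j}(gx)).
\end{equation}
It is a closed condition involving only the site $(g,j)$ and the sites in $E_jg$. Let $\Omega\subseteq A^\Lambda$ be the compact invariant set of configurations obeying all the rules.

\begin{lemma}\label{lem:extensor}
Every $L\in\mathcal L$ is an absolute extensor for $\Omega$.
\end{lemma}

\begin{proof}
Let $C\subseteq\Omega$ be closed and let $\psi\colon C\to L$. Extend $\psi$ to a map from an open neighbourhood $O$ of $C$ in $A^\Lambda$ to a finite subcomplex of $L$. Fix a configuration in $A^\Lambda$, and let $\iota_E\colon A^E\to A^\Lambda$ fill in the sites outside $E$ using it. As the finite set $E$ increases to $\Lambda$, the maps $\iota_E\circ\pr_E$ converge uniformly to the identity. So for large $E$ we have $\iota_E(\pr_E(C))\subseteq O$, and $\psi\circ\iota_E\circ\pr_E$ is homotopic to $\psi$ on $C$.

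Choose $U$ in the base with $\pr_E(C)\subseteq U$ and $\overline U\subseteq\iota_E^{-1}(O)$. There is $j$ such that $E_j=E$, $U_j=U$, and $\phi_j\colon\overline U\to L$ is homotopic to $\psi\circ\iota_E|_{\overline U}$. By \eqref{eq:rule}, the coordinate map $x\mapsto x(1_G,j)$ from $\Omega$ to $A_j\subseteq L$ agrees with $\phi_j\circ\pr_E$ on $C$. Thus $\psi|_C$ is homotopic to a map which extends over $\Omega$, and so it extends.
\end{proof}

Call $\Phi\subseteq\Lambda$ \emph{hereditary} if $E_jg\subseteq\Phi$ whenever $(g,j)\in\Phi$ and $j\geq1$. Unions and right translates of hereditary sets are hereditary. Every finite set is contained in a finite hereditary set, because $E_j$ is finite and involves only levels below $j$. A \emph{pattern} on a hereditary set $\Phi$ is an element of $A^\Phi$ which obeys the rules at all sites of $\Phi$.

\begin{lemma}\label{lem:pattern}
Let $w$ be a pattern on a hereditary set $\Phi$. Put
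\[
\Omega(w)\coloneqq\{x\in\Omega:\pr_\Phi(x)=w\}\qquad\text{and}\qquad R\coloneqq\{g\in G:(g,0)\notin\Phi\}.
\]
Then the projection $\Omega(w)\to A_0^R$ is injective on $h^*$. In particular, $\Omega(w)\neq\emptyset$.
\end{lemma}

\begin{proof}
Enumerate the sites of positive level outside $\Phi$ as $v_1,v_2,\dots$ in such a way that each set
\[
\Phi_n\coloneqq\Phi\cup(G\times\{0\})\cup\{v_1,\dots,v_n\}
\]
is hereditary. To do this, exhaust $\Lambda$ by finite hereditary sets, and list the new sites at each stage in order of increasing level.

Let $W_n$ be the compactum of patterns on $\Phi_n$ which extend $w$. There are no rules at level $0$, so $W_0\cong A_0^R$. If $v_n=(g,j)$, then $W_n$ is obtained from $W_{n-1}$ by the construction of Lemma~\ref{lem:one}, applied to $K_j\subseteq A_j$ and to the pullbacks of $U_j$ and $\phi_j$ along the restriction to $E_jg$. So each map $W_n\to W_{n-1}$ is injective on $h^*$. Since $\Omega(w)$ is the inverse limit of the $W_n$, the lemma follows from the continuity of $h^*$.
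\end{proof}

\section{Minimal actions of infinite mean dimension}\label{S:minimal}

Fix a free minimal action of $G$ on the Cantor set $Y$, and an invariant probability measure $\nu$ on $Y$. The orbits are infinite, so $\nu$ has no atoms. We use $Y$ to decide which coordinates to freeze.

\begin{proposition}\label{prop:minimal}
There is a minimal closed invariant set $X\subseteq Y\times\Omega$ whose fibre over each $y\in Y$ has the form $\Omega(w_y)$, for a pattern $w_y$ on a hereditary set $\Phi_y$, and such that
\begin{equation}\label{eq:half}
\nu\big(\{y:(g,0)\in\Phi_y\}\big)\leq\tfrac12,\qquad g\in G.
\end{equation}
\end{proposition}

\begin{proof}
An \emph{instruction} is a triple $(V,E,w)$, where $V\subseteq Y$ is clopen and $w$ is a pattern on a finite hereditary set $E$. A point $(y,x)\in Y\times\Omega$ \emph{follows} it if
\[
gy\in V\quad\Longrightarrow\quad\pr_E(gx)=w,\qquad g\in G.
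\]
The points following a family of instructions form a closed invariant set. Over a given $y$, the family prescribes the values of $x$ on the hereditary set $\Phi_y$ which is the union of the sets $Eg$ with $gy\in V$. Call the family \emph{consistent} if, for every $y$, these prescriptions agree where they overlap. In that case they form a pattern $w_y$ on $\Phi_y$, since each set $Eg$ is hereditary. The fibre over $y$ is then $\Omega(w_y)$, which is non-empty by Lemma~\ref{lem:pattern}.

Let $O_1,O_2,\dots$ be a base for the topology of $Y\times\Omega$. We build a consistent family by adding at most one instruction at each step $n\geq1$. Let $X_{n-1}$ be the set of points following the instructions chosen before step $n$, so that $X_0=Y\times\Omega$. If $O_n\cap X_{n-1}$ is empty, we add nothing. Otherwise, pick $(y_0,x_0)$ in this set. Choose a finite hereditary set $E$ and a clopen neighbourhood $V$ of $y_0$ such that, with $w\coloneqq\pr_E(x_0)$,
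\begin{equation}\label{eq:inside}
V\times\Omega(w)\subseteq O_n.
\end{equation}
Then shrink $V$ around $y_0$ so that the following hold.
\begin{enumerate}[(1)]
\item\label{s1} If $g\neq1_G$ and $E\cap Eg\neq\emptyset$, then $gV\cap V=\emptyset$.
\item\label{s2} If $(V',E',w')$ is an earlier instruction and $E\cap E'g\neq\emptyset$, then $gV$ is either contained in $V'$ or disjoint from it.
\item\label{s3} $|E|\,\nu(V)\leq2^{-n-1}$.
\end{enumerate}
This is possible because \ref{s1} and \ref{s2} concern finitely many group elements, the action on $Y$ is free, and $\nu$ has no atoms.

Add the instruction $(V,E,w)$. By \ref{s1}, the distinct translates of $E$ that it prescribes over any one point of $Y$ are disjoint. To compare it with an earlier instruction $(V',E',w')$, it is enough by equivariance to consider $y\in V$ and a site $v\in E\cap E'g$ with $gy\in V'$. Then $gy_0\in V'$ by \ref{s2}. Since $(y_0,x_0)$ follows the earlier instruction, that instruction prescribes the value $x_0(v)=w(v)$ at $v$. So the enlarged family is consistent.

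The family of all the chosen instructions is therefore consistent, and we put $X\coloneqq\bigcap_nX_n$. Suppose that $O_n$ meets $X$. Then an instruction $(V,E,w)$ was added at step $n$. For any $(y,x)\in X$, minimality of $Y$ gives $g$ with $gy\in V$, and then $g(y,x)\in O_n$ by \eqref{eq:inside}. So $X$ is minimal.

Finally, an instruction $(V,E,w)$ prescribes the site $(g,0)$ over $y$ exactly when $s^{-1}gy\in V$ for some $(s,0)\in E$. The set of such $y$ is clopen and has measure at most $|E|\,\nu(V)$. Summing \ref{s3} over $n$ gives \eqref{eq:half}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $X$ be as in Proposition~\ref{prop:minimal}. The action on $X$ is minimal, and it is free because the action on $Y$ is. The fibres of $X\to Y$ are closed subsets of $\Omega$. So every $L\in\mathcal L$ is an absolute extensor for $X$, by Lemmas~\ref{lem:extensor} and~\ref{lem:fibres}.

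It remains to estimate the mean dimension. For $i\geq1$, let $z_i\colon X\to\T$ send $(y,x)$ to the $i$-th coordinate of $x(1_G,0)\in\T^\N$. Fix $d\geq1$, and put
\[
\U\coloneqq\bigvee_{i=1}^dz_i^{-1}\big(\{\T\setminus\{1\},\T\setminus\{-1\}\}\big).
\]
Let $F\subseteq G$ be finite and non-empty. By \eqref{eq:half}, there is $y\in Y$ for which
\[
F'\coloneqq\{g\in F:(g,0)\notin\Phi_y\}
\]
has at least $|F|/2$ elements. Put $q\coloneqq d|F'|$, and let $f=(f_1,\dots,f_q)\colon X\to\T^q$ have as its coordinates the functions $z_i\circ g$ with $i\leq d$ and $g\in F'$. On the fibre $\Omega(w_y)$, the map $f$ is the projection in Lemma~\ref{lem:pattern}, followed by a coordinate projection, which has a section. Hence
\begin{equation}\label{eq:inj}
f^*\colon h^*(\T^q)\to h^*(X)\quad\text{is injective.}
\end{equation}

Suppose that $\D(\U^F)\leq q-1$. By Lemma~\ref{lem:colour}, $X$ is covered by closed sets $C_1,\dots,C_q$, each contained in a $\U^F$-small open set. Each $f_l$ maps every member of $\U^F$ into a proper arc, so $f_l|_{C_l}$ is homotopic to the constant $1$. By homotopy extension, $f_l$ is homotopic to a map equal to $1$ on $C_l$. Thus $f$ is homotopic to a map into the set of points having some coordinate equal to $1$, which is the $(q-1)$-skeleton of $\T^q$. The product of the $q$ degree one generators of $h^*(\T^q)$ vanishes on this skeleton, and it is non-zero by the K\"unneth formula. This contradicts \eqref{eq:inj}.

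Therefore $\D(\U^F)\geq q\geq d|F|/2$ for every $F$. So $\mdim(X,G)\geq d/2$ for every $d$.
\end{proof}

\section{The threshold theorem and crossed products}\label{S:final}

\begin{proof}[Proof of Theorem~\ref{A}]
The implication \ref{A3}$\Rightarrow$\ref{A1} is Theorem~\ref{thm:zero}, and \ref{A1}$\Rightarrow$\ref{A2} is trivial. By Theorem~\ref{thm:acyclic}, we may apply Theorem~\ref{C} to the first Morava $K$-theory at an odd prime and $\mathcal L=\{K(\Z,3)\}$. This gives a free minimal action of infinite mean dimension on a compactum $X$ with $\dim_\Z X\leq3$. So \ref{A2} fails for every $n\geq3$. Note that $\dim_\Z X=3$, by Theorem~\ref{thm:zero}.
\end{proof}

\begin{remark}
Integral coefficients are essential in Theorem~\ref{thm:zero}. Fix an odd prime $p$. In the proof above we may add to $\mathcal L$ the complexes $K(\Z/p,2)$, $K(\mathbb Q,1)$, and $K(\Z/\ell,1)$ for all primes $\ell\neq p$. The first is $h$-acyclic by Theorem~\ref{thm:acyclic}, and the others have trivial reduced mod $p$ homology. The resulting minimal system has infinite mean dimension, although its cohomological dimension is at most two over $\Z/p$ and at most one over every other prime field.
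\end{remark}

\begin{proof}[Proof of Corollary~\ref{Cor}]
If a free minimal action of $\Z^d$ on a compactum has mean dimension zero, then its crossed product is $\mathcal Z$-stable. This is due to Elliott and Niu for $d=1$ (\cite{EN1}) and to Niu in general (\cite{Ni}). So (i) follows from Theorem~\ref{thm:zero}.

For every free minimal action of $\Z^d$ on a compactum, the radius of comparison of the crossed product is half the mean dimension, including when the latter is infinite. See \cite{OAI} for $d=1$, and \cite[Theorem 1.2]{EN2} with the comment following it for general $d$. Applying this to the action constructed in the proof of Theorem~\ref{A} gives a crossed product with infinite radius of comparison. It is not $\mathcal Z$-stable, because simple unital exact $\mathcal Z$-stable $C^*$-algebras have strict comparison (\cite{Ro}). This proves (ii).
\end{proof}

\end{document}
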